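\documentclass{amsart}

\usepackage{amsmath,amsfonts,amsthm,amssymb,mathrsfs}
\usepackage{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}

\allowdisplaybreaks[4]

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\def\eps{\varepsilon}
\def\xR{\mathbb{R}}
\def\xT{\mathbb{T}}
\def\xZ{\mathbb{Z}}
\def\fp{\mathfrak{p}}
\def\sx{\mathsf{x}}
\def\st{\mathsf{t}}
\def\bE{\mathbf{E}}
\def\cB{\mathcal{B}}
\def\cC{\mathcal{C}}
\def\cD{\mathcal{D}}
\def\cG{\mathcal{G}}
\def\cK{\mathcal{K}}
\def\cO{\mathcal{O}}
\def\cS{\mathcal{S}}

\title{Shock-Free Oscillations of a Gas Driven by a Periodic Piston}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that an inviscid isentropic gas in a closed tube, driven by a piston of small amplitude, has a smooth time-periodic motion for most driving frequencies. No dissipation is assumed. At high frequency and with piston acceleration of order one, most KAM circles of a standard map give exact shock-free solutions, and conversely small shock-free solutions give invariant circles. This justifies a picture obtained formally by Mortell and Seymour. The Euler equations are reduced exactly to a nonlocal conjugacy equation on the circle, which is solved with a para-inverse and the ordinary implicit function theorem.
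\end{abstract}

\maketitle

\section{Introduction}
\subsection{Organization of the Paper}
\emph{Can an inviscid gas in a closed tube follow a periodically vibrating piston for all time without forming a shock?}

The question goes back to the first nonlinear theories of the closed tube \cite{Betchov,Chester}. Linear acoustics answers yes, away from resonance. On the other hand, sound waves steepen, and in a closed tube nothing removes them before they break. To our knowledge, the existence of a smooth periodic response has remained open. We show that it exists for a set of frequencies of asymptotically full measure. We also treat the high frequency regime in which a wave is distorted by a finite amount on each crossing of the tube. There the answer is governed by the invariant circles of an area-preserving map.

Section \ref{Model} integrates the equations along characteristics and obtains a conjugacy equation on the circle, whose limit is the equation for an invariant circle of a standard map. Section \ref{Para} proves an implicit function theorem for equations having only an approximate right inverse with loss of derivatives. Section \ref{Exist} constructs that inverse and proves the main theorems.

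We use the mass coordinate $x\in[0,1]$. The velocity $u$ and the specific volume $v$ satisfy
\begin{equation}\label{Piston}
\left\{\begin{aligned}
&v_t-u_x=0,\qquad u_t+p(v)_x=0,\\
&u(t,0)=0,\qquad u(t,1)=\eps f(\omega t).
\end{aligned}\right.
\end{equation}
The pressure $p$ is any $C^\infty$ function near $v=1$ with $p'(1)<0$, and the units are chosen so that $p'(1)=-1$. The function $f$ is $C^\infty$, $2\pi$-periodic and of mean zero. By a \emph{periodic solution} we mean a solution on $\xR\times[0,1]$ of period $2\pi/\omega$ in $t$, such that the length $\int_0^1v\,dx$ of the tube has time average $1$. Thus both the mass of the gas and the trajectory of the piston are prescribed.

\begin{theorem}[Small Amplitude]\label{Thm1}
Given $L,\eta>0$, there are constants $\eps_0>0$ and $C_0,C_1,\dots$ with the following property. For $0<\eps<\eps_0$ there is a compact set $\Omega_\eps\subset(0,L]$ of measure at least $L-\eta$, such that for every $\omega\in\Omega_\eps$ the problem \eqref{Piston} has a periodic solution of class $C^\infty$ with
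$$
|u|_{C^k}+|v-1|_{C^k}\leq C_k\eps,\qquad k\geq0.
$$
\end{theorem}

In the \emph{finite rate} regime we take $\eps=1/N$ and $\omega=\pi N+s$, where $N$ is a large integer and $s\in[0,\pi]$. The acceleration of the piston is then of order one. Consider the standard map
\begin{equation}\label{Std}
\Phi(\varphi,J)=\big(\varphi+J+\pi p''(1)f(\varphi),\ J+\pi p''(1)f(\varphi)\big)
\end{equation}
on the cylinder $\xT\times\xR$, where $\xT=\xR/2\pi\xZ$. An \emph{invariant circle} is a homotopically non-trivial invariant Jordan curve. It is a Lipschitz graph by Birkhoff's theorem \cite{Herman}, and we call $\frac1{2\pi}\oint J\,d\varphi$ its \emph{height}. Put
\begin{equation}\label{Dio}
\cD_\gamma=\big\{\rho\in\xR:\ |e^{ik\rho}-1|\geq\gamma|k|^{-3/2}\ \text{ for all }k\in\xZ\setminus\{0\}\big\}.
\end{equation}
The union of these sets over $\gamma>0$ has full measure. A \emph{KAM circle} is an invariant circle of the form $\theta\mapsto(\varphi(\theta),\varphi(\theta)-\varphi(\theta-\rho))$, where $\rho$ lies in this union, $\varphi(\theta)-\theta$ is smooth and periodic, $\varphi'>0$, and
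\begin{equation}\label{Hull}
\varphi(\theta+\rho)-2\varphi(\theta)+\varphi(\theta-\rho)=\pi p''(1)f(\varphi(\theta)).
\end{equation}
Let $\cS$ be the set of $s\in[0,\pi]$ such that $\Phi$ has a KAM circle of height $2s$.

\begin{theorem}[Finite Rate]\label{Thm2}
Given $\eta>0$, there are $N_0$ and $C$ with the following property. For $N\geq N_0$ there is a compact set $\cS_N\subset[0,\pi]$ with $|\cS\setminus\cS_N|\leq\eta$, such that for every $s\in\cS_N$ the problem \eqref{Piston} with $\eps=1/N$ and $\omega=\pi N+s$ has a periodic solution of class $C^\infty$ with
$$
|u|_{C^0}+|v-1|_{C^0}\leq C/N,\qquad |u|_{C^1}+|v|_{C^1}\leq C.
$$
\end{theorem}

No smallness of $f$ is required here. The next theorem shows that invariant circles are also necessary.

\begin{theorem}[Converse]\label{Thm3}
Suppose $p''(1)\neq0$. There is $\eta_0>0$, depending only on $p$, with the following property. Assume that along a sequence $N\to\infty$ the problem \eqref{Piston} with $\eps=1/N$ and $\omega=\pi N+s_N$ has periodic solutions of class $C^1$ with $|u|_{C^0}+|v-1|_{C^0}\leq\eta_0$, and that $s_N\to s$. Then $\Phi$ has an invariant circle of height $2s$.
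\end{theorem}

\begin{remark}
Take $f=A\sin$ and put $K=\pi|p''(1)A|$. If $K$ is small, classical KAM theory shows that $\cS$ fills most of $[0,\pi]$, so most high frequencies admit a shock-free response. If $K>4/3$ \cite{Mather}, or even $K\geq63/64$ \cite{MP}, then $\Phi$ has no invariant circle. By Theorem \ref{Thm3}, for large $N$ \emph{no} frequency in $[\pi N,\pi(N+1)]$ then admits a small $C^1$ periodic solution.
\end{remark}

\begin{remark}
Some frequencies must be removed in Theorem \ref{Thm1}. If $\hat f(k)\neq0$ and $k\omega\in\pi\xZ$, the linearized problem has no periodic solution, so \eqref{Piston} has no family of periodic solutions of size $O(\eps)$ in $C^1$. We make no claim about stability, about frequencies within $O(\sqrt\eps)$ of a fixed resonance, or about invariant circles which are not KAM circles.
\end{remark}

\subsection{A Brief Review of History}
If the piston is at rest and $p''>0$, every small non-constant smooth solution of \eqref{Piston} breaks down \cite{Lax}, and small entropy solutions decay \cite{GL}. With a moving piston, periodic shocks are observed near the resonant frequencies \cite{SH}. They were explained by the asymptotic theories of Betchov \cite{Betchov} and Chester \cite{Chester}. Away from resonance one can expand a smooth solution formally in powers of $\eps$, but the expansion involves the small divisors $\sin k\omega$. Mortell and Seymour \cite{MS,SM} studied the finite rate regime. They derived an approximate functional equation, equivalent to the invariance of a graph under \eqref{Std}, computed continuous solutions of it, and associated shocks with their absence. Theorems \ref{Thm2} and \ref{Thm3} establish this correspondence for the exact equations.

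The rigorous constructions that we know of rely on a mechanism absent from \eqref{Piston}. Matsumura and Nishida \cite{MN} treat a viscous gas, Rabinowitz \cite{Rabinowitz} a damped wave equation, and Qu \cite{Qu} dissipative boundary conditions. In the supersonic flows of Yuan \cite{Yuan}, all waves leave the domain. Greenberg and Rascle \cite{GR} use specially designed constitutive laws. Temple and Young \cite{TY} construct unforced periodic sound waves, for which a non-constant entropy profile is essential. Small divisors were overcome for the forced Kirchhoff equation by Baldi \cite{Baldi}, but there the wave speed does not depend on $x$ and waves do not steepen.

Our proof uses several known techniques. The integration along characteristics is a form of Riemann's method. Approximate right inverses are due to Zehnder \cite{Zehnder}, and the splitting of a variation into tangential and transversal parts is customary in KAM theory \cite{LGJV}. The reduction of lower order terms to constant coefficients follows Iooss, Plotnikov and Toland \cite{IPT}. The replacement of Nash--Moser iteration by a fixed point equation for a para-inverse is due to H\"ormander \cite{H85,H90}. To accommodate an approximate inverse we use a device of Alazard and Shao \cite{AS}: the term that is linear in the error is left out of the fixed point equation and absorbed afterwards.

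\subsection{Notation and Convention}\label{Notation}
For a function $z$ on $\xT$ we write $\langle z\rangle$ for its mean, and $\partial^{-1}z$ for the primitive of mean zero of $z-\langle z\rangle$. Given $\rho$, we set
$$
z_\pm(\theta)=z(\theta\pm\rho),\qquad \Delta z=z_+-z.
$$
The norm of $H^r(\xT)$ is $\|\cdot\|_r$. For $j\geq0$, $S_j$ is the projection on the Fourier modes $|k|\leq2^j$, and $S_{-1}=0$. Functions may be vector-valued, and scalars are regarded as constant functions.

Let $F(V,\fp)[z_1,\dots,z_l]$, $l\geq0$, depend on a function $V$, on a finite-dimensional parameter $\fp$ near $\fp_0$, and linearly on each $z_i$. It is \emph{tame with loss $d$} if, for $\|V\|_d+|\fp-\fp_0|$ small and all $r\geq0$,
\begin{equation}\label{Tame}
\|F(V,\fp)[z_1,\dots,z_l]\|_r\leq C_r\Big((1+\|V\|_{r+d})\prod_i\|z_i\|_d+\sum_i\|z_i\|_{r+d}\prod_{i'\neq i}\|z_{i'}\|_d\Big).
\end{equation}
It is \emph{smooth tame} if it is $C^\infty$ and each derivative in $(V,\fp)$ is tame, with a loss that may depend on the order. This class is closed under composition. It contains products, derivatives, substitution into smooth functions, translations, integration over an interval depending smoothly on $\fp$, and Fourier multipliers whose symbols have all $\fp$-derivatives of polynomial growth; see \cite[Part II]{Hamilton}.

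A linear operator $F(V,\fp)$ has \emph{order} $m$ if for some $d$, for $\|V\|_d+|\fp-\fp_0|$ small and all $r\geq d$,
\begin{equation}\label{Order}
\|F(V,\fp)z\|_r\leq C_r\big(\|z\|_{r+m}+(1+\|V\|_{r+d})\|z\|_d\big).
\end{equation}
Orders add under composition. Translations and multiplications by tame functions have order $0$. Tame linear functionals, and integral operators on $\xT$ with tame smooth kernels, have every order.

\section{Standard Map as Limiting Model}\label{Model}
The differential equations are invariant under $(t,x)\mapsto(\omega t,\omega x)$. From now on we therefore work on $\xR\times[0,\omega]$, with period $2\pi$ in $t$. The two regimes are treated together:
$$
N=0,\ \eps\text{ small}\qquad\text{or}\qquad N\text{ large},\ \eps=1/N.
$$
We put $\kappa=N\eps\in\{0,1\}$. After a translation of time, the piston condition reads $u(t,\omega)=\eps f(t-\pi N)$.

\subsection{Integration along Characteristics}
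Let $w=\int_v^1\sqrt{-p'}$, and regard $v$ and $n=(-p'(v))^{-1/2}$ as functions of $w$. Then
$$
v'(w)=-n(w),\qquad n(0)=1,\qquad \nu:=n'(0)=-p''(1)/2.
$$
In terms of the Riemann invariants $a=(w+u)/2$ and $b=(w-u)/2$, the equations become
\begin{equation}\label{Riemann}
a_x+n(a+b)a_t=0,\qquad b_x-n(a+b)b_t=0.
\end{equation}
At the wall $x=0$ we have $a=b=:q(t)$. If the two characteristics through $(t,x)$ meet the wall at times $\alpha\leq\beta$, then $a=q(\alpha)$ and $b=q(\beta)$. The next lemma recovers $(t,x)$ from $(\alpha,\beta)$. It does not require $q$ to be monotone. Unless an argument is displayed, $n$ and $v$ are evaluated at $a+b$, and $u=a-b$.

\begin{lemma}\label{Kernel}
There are smooth functions $X,Y,Z$ of $(a,b,q)$ near $0\in\xR^3$ with the following property. For every $C^1$ function $q$ of small supremum norm, put $a=q(\alpha)$, $b=q(\beta)$ and
\begin{equation}\label{Rep}
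x=\int_\alpha^\beta X(a,b,q(\tau))\,d\tau,\quad
t=\alpha+\int_\alpha^\beta Y(a,b,q(\tau))\,d\tau,\quad
\ell=\int_\alpha^\beta Z(a,b,q(\tau))\,d\tau.
\end{equation}
Then
\begin{equation}\label{Char}
t_\alpha=-nx_\alpha,\qquad t_\beta=nx_\beta,\qquad d\ell=v\,dx+u\,dt.
\end{equation}
The kernels satisfy
\begin{gather}
Y_a=-nX_a,\qquad Y_b=nX_b,\qquad (Y+nX)|_{q=a}=1,\qquad (Y-nX)|_{q=b}=0,\label{K1}\\
X(a,b,a)=\frac1{2\sqrt{n(a+b)\,n(2a)}},\qquad X(a,b,b)=\frac1{2\sqrt{n(a+b)\,n(2b)}},\label{K2}
\end{gather}
and, up to terms of second order,
\begin{equation}\label{K3}
X=\frac12-\frac\nu4(a+b)-\frac\nu2q,\qquad Y=\frac12+\frac\nu4(a-b),\qquad Z-X=-q.
\end{equation}
\end{lemma}

\begin{proof}
With $P^\pm=Y\pm nX$, the conditions \eqref{K1} are equivalent to the Goursat problem
\begin{equation}\label{Goursat}
P^+_a=\frac{n'}{2n}(P^+-P^-),\qquad P^-_b=-\frac{n'}{2n}(P^+-P^-),\qquad P^+|_{a=q}=1,\qquad P^-|_{b=q}=0.
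\end{equation}
Integrate these equations on the rectangle with opposite corners $(q,q)$ and $(a,b)$, and rescale the rectangle to $[0,1]^2$. This gives a linear equation in $C^0([0,1]^2)$ whose operator is close to the identity and depends smoothly on $(a,b,q)$. Hence \eqref{Goursat} has a unique solution near $0$, and it is smooth. On each of the lines $a=q$ and $b=q$, \eqref{Goursat} is an ordinary differential equation for $P^+-P^-=2nX$, with solution $\sqrt{n(a+b)/n(2q)}$. This is \eqref{K2}.

For fixed $q$, the form $v\,dX+u\,dY$ in the variables $(a,b)$ is closed by \eqref{K1}. Let $Z$ be its primitive which equals $vX$ at $a=b=q$. On $b=q$ we have $\partial_a(Z-vX-uY)=nX-Y=0$, and on $a=q$ we have $\partial_b(Z-vX-u(Y-1))=nX+Y-1=0$. Therefore
\begin{equation}\label{K4}
Z=vX+uY\ \text{ if }q=b,\qquad Z=vX+u(Y-1)\ \text{ if }q=a.
\end{equation}
Now differentiate \eqref{Rep}. For instance,
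\begin{equation}\label{xab}
x_\beta=X(a,b,b)+q'(\beta)\int_\alpha^\beta X_b\,d\tau,\qquad
x_\alpha=-X(a,b,a)+q'(\alpha)\int_\alpha^\beta X_a\,d\tau.
\end{equation}
By \eqref{K1}, \eqref{K4} and the definition of $Z$, the boundary terms and the integral terms satisfy \eqref{Char} separately. Finally, to first order $P^+=1+\frac\nu2(a-q)$ and $P^-=-\frac\nu2(b-q)$. The derivatives of $Z-X$ in $a$ and $b$ vanish at $0$, and $Z-X=(v(2q)-1)X$ at $a=b=q$. This gives \eqref{K3}.
\end{proof}

Since $\ell=0$ at the wall, $\ell=\int_0^xv\,dx$ is the Eulerian position. The condition on the length of the tube says that $\ell-x$ has time average zero at $x=\omega$.

\subsection{The Conjugacy Equation}
A characteristic leaving the wall at time $\alpha$ is reflected by the piston and returns at some time $\beta$. We look for solutions for which $\alpha\mapsto\beta$ is conjugate to a translation by $2\pi N+\rho$. The unknowns are functions $T,y$, with $T(\theta)-\theta$ and $y$ periodic and $T'>0$, related to the previous variables by
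\begin{equation}\label{Sub}
q(T(\theta))=\eps y(\theta),\qquad \alpha=T(\theta),\qquad \beta=T(\theta')+2\pi N.
\end{equation}
Put $c=\pi\kappa\nu$ and $\bar y=\frac1{2\pi}\oint y\,dT$. For a kernel $F(a,b,q)$ write
$$
[F](\theta,\theta')=\int_\theta^{\theta'}F\big(y(\theta),y(\theta'),y(\tau)\big)\,dT(\tau),
$$
and let $[F]_\xT$ be the same integral taken over one period. Set $X^\eps(a,b,q)=X(\eps a,\eps b,\eps q)$, define $Y^\eps,Z^\eps$ likewise, and put
$$
\widetilde X=\kappa\Big(\frac{X^\eps-1/2}\eps+\frac{\nu q}2\Big),\qquad
\widetilde Y=\kappa\,\frac{Y^\eps-1/2}\eps,\qquad
\widetilde Z=\frac{Z^\eps-X^\eps}\eps.
$$
These kernels are smooth in $\eps$ across $0$. With
$$
\sx=[X^\eps]+[\widetilde X]_\xT,\qquad \st=T(\theta)+[Y^\eps]+[\widetilde Y]_\xT,
$$
the formulas \eqref{Rep} become
\begin{equation}\label{Rep2}
x=\pi N+\sx-c\bar y,\qquad t=\pi N+\st,\qquad \ell-x=\eps[\widetilde Z]+\kappa[\widetilde Z]_\xT.
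\end{equation}
The integer $N$ no longer appears in $\sx$ and $\st$. For fixed $\kappa$ we may thus treat $\eps$ as a real parameter near $0$.

We introduce two more unknowns $\sigma,\mu\in\xR$ and define
\begin{equation}\label{E}
\bE(\theta,\theta')=\begin{pmatrix}\sx-\sigma\\ y(\theta')-y(\theta)+f(\st)-\mu\end{pmatrix},\qquad
E(\theta)=\bE(\theta,\theta+\rho).
\end{equation}
Let $\varphi(\theta)=\st(\theta,\theta+\rho)$, and put
\begin{equation}\label{Lambda}
\Lambda=\oint\big(\eps^\kappa[\widetilde Z]+\kappa[\widetilde Z]_\xT\big)(\theta,\theta+\rho)\,d\varphi(\theta),
\end{equation}
where $\eps^0=1$. The \emph{conjugacy equation} $E=0$ says that the line $\theta'=\theta+\rho$ is mapped to $x=\omega$, where
\begin{equation}\label{Freq}
\omega=\pi N+s,\qquad s=\sigma-c\bar y,
\end{equation}
and that $u=\eps(f(t-\pi N)-\mu)$ there. The equation $\Lambda=0$ is the condition on the length. The constant $\mu$ will vanish by conservation of mass.

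\subsection{The Limiting Equation}\label{Limit}
Let $\eps=0$. By \eqref{K3},
$$
\sx=\frac{T(\theta')-T(\theta)}2-\frac c2\big(y(\theta)+y(\theta')\big),\qquad
\st=\frac{T(\theta')+T(\theta)}2+\frac c2\big(y(\theta)-y(\theta')\big).
$$
With $I=\sigma+cy$, the equation $E=0$ is therefore equivalent to
\begin{equation}\label{Lim}
\varphi=T+I=T_+-I_+,\qquad \Delta y=\mu-f(\varphi).
\end{equation}
Every solution has $\mu=0$, because
$$
2\pi\mu=\oint\Delta y\,d\varphi=\oint y_+\,d(T_+-cy_+)-\oint y\,d(T+cy)=0.
$$
It follows that $(T_+,I_+)$ is the image of $(T,I)$ under the area-preserving map
\begin{equation}\label{Map}
(T,I)\longmapsto\big(T+2I-cf(T+I),\ I-cf(T+I)\big).
\end{equation}
Since $-2c=\kappa\pi p''(1)$, in the coordinates $(\varphi,J)=(T+I,2I)$ this is the map \eqref{Std} with $f$ replaced by $\kappa f$. We denote it by $\Phi_\kappa$. The curve $(T,I)$ has height $\frac1\pi\oint I\,dT=2(\sigma+c\bar y)$.

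Conversely, take a KAM circle of $\Phi_\kappa$ of height $2s$, and put
$$
T=\tfrac12(\varphi+\varphi_-),\qquad I=\tfrac12(\varphi-\varphi_-),\qquad \sigma=s,\qquad\mu=0.
$$
If $c\neq0$, let $y=(I-\sigma)/c$. If $c=0$, then $\varphi'=1$ and $I=s=\rho/2$, and we let $y$ be the smooth solution of mean zero of $\Delta y=-f(\varphi)$. In both cases we obtain a solution of \eqref{Lim} with
\begin{equation}\label{Base}
\bar y=0,\qquad T'+cy'=\varphi'>0,\qquad T'-cy'=\varphi_-'>0.
\end{equation}
We call it a \emph{base solution}.

\begin{lemma}\label{Twist}
Let $(\dot T,\dot y,\dot\sigma,\dot\rho)$ solve the linearization of \eqref{Lim}, with $\mu=0$ fixed, at a base solution. Then the variation of $\sigma+c\bar y$ is a positive multiple of $\dot\rho$.
\end{lemma}

\begin{proof}
Put $\xi=\dot T/T'$ and $W=T'\dot I-I'\dot T$. The differential of \eqref{Map} sends $(T',I')$ to $(T',I')_+$, and sends $(\dot T,\dot I)$ to $(\dot T,\dot I)_++\dot\rho\,(T',I')_+$. Hence $W_+=W$, so $W$ is constant. Integration by parts shows that $W$ is the variation of $\frac1{2\pi}\oint I\,dT=\sigma+c\bar y$. Linearizing $T+I=T_+-I_+$ gives
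$$
\xi\varphi'+W/T'=(\xi_++\dot\rho)\varphi'-W/T'_+.
$$
Dividing by $\varphi'$ and taking the mean, we get $\dot\rho=W\big\langle(1/T'+1/T'_+)/\varphi'\big\rangle$.
\end{proof}

\section{A Para-inverse Theorem with Parameters}\label{Para}
In this section $E$ is an arbitrary smooth tame map. The solution $V(\fp)$ below is defined and differentiable for \emph{all} parameters near $\fp_0$, although it solves the equation only for the non-resonant ones. This will make the measure estimate elementary.

\begin{proposition}\label{IFT}
Let $E(V,\fp)$, $B(V,\fp)$, $\Psi(V,\fp)g$, $R(V,\fp)g$ and $Q(V,\fp)[e,g]$ be smooth tame, where $B$ is scalar, and put $\widehat E=(E,B)$. Assume that $E(0,\fp_0)=0$, that $R(0,\fp_0)=0$, and that $R$ has negative order. Let $\cG$ be a set of parameters such that for $\fp\in\cG$, all small $V$ and all $g$,
\begin{equation}\label{Approx}
D_VE(V,\fp)\,\Psi(V,\fp)g=g+R(V,\fp)g+Q(V,\fp)\big[\widehat E(V,\fp),g\big].
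\end{equation}
Then for every sufficiently large $r_0$ there is a map $\fp\mapsto V(\fp)$, defined near $\fp_0$, of class $C^1$ with values in $H^{r_0}$ and bounded in every $H^r$, such that:
\begin{enumerate}
\item[(i)] if $E(0,\fp)=0$, then $V(\fp)=0$;
\item[(ii)] if $\fp\in\cG$ and $B(V(\fp),\fp)=0$, then $E(V(\fp),\fp)=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
We omit $\fp$ from the notation.

\emph{Step 1: Preparation.} Replace $\Psi$ by $\Psi\sum_{i<M}(-R)^i$. Then \eqref{Approx} holds with a new $Q$, and with $-(-R)^M$ in place of $R$. A derivative of $R^M$ of order at most two is a sum of products of at least $M-2$ copies of $R$ and at most two derivatives of $R$. The latter have finite orders independent of $M$. Taking $M$ large, we may thus assume that $R$ and its first two derivatives have order $-1$. For the derivatives, the directions of differentiation are counted as part of $V$ in \eqref{Order}.

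Fix $d$ so large that these estimates hold, and that all five maps and their derivatives up to order four are tame with loss $d$. Let $r_0\geq3d+1$ and $r_1=r_0+d+1$.

We write $z_j\in\cO(m)$ if $\|z_j\|_r\leq C_r2^{j(r-m)}$ for all $r\geq0$ and $j\geq0$. By \eqref{Tame}, if $\|U_j\|_d$ is small and $\|U_j\|_{r+d}\leq C_r2^{jr}$, then for $l\geq1$
\begin{equation}\label{Rule}
z_j^i\in\cO(m_i)\quad\Longrightarrow\quad F(U_j)[z_j^1,\dots,z_j^l]\in\cO\Big(\sum_i(m_i-d)\Big).
\end{equation}

\emph{Step 2: The para-inverse and its remainders.} For $(V,g)$ small in $H^{r_0}\times H^{r_1}$, define
$$
g_j=(S_j-S_{j-1})g,\qquad V_j=\Psi(S_jV)g_j,\qquad W_j=\sum_{i<j}V_i,\qquad \widetilde V=\sum_{j\geq0}V_j.
$$
We have $g_j\in\cO(r_1)$, hence $V_j\in\cO(r_1-d)$ by \eqref{Rule}. So the last series converges in $H^{r_0}$. For $\tau\in[0,1]$ put
$$
Z_{j,\tau}=W_j+\tau V_j-S_j\widetilde V=(1-S_j)W_j+\tau V_j-S_j\sum_{i\geq j}V_i.
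$$
For $i<j$ we use $\|(1-S_j)V_i\|_r\leq C2^{j(r-r')}\|V_i\|_{r'}$ with $r'>\max(r,r_1)$. For $i\geq j$ we use $\|S_jV_i\|_r\leq C2^{jr}\|V_i\|_0$. Summing in $i$ gives $Z_{j,\tau}\in\cO(r_1-d)$, with constants proportional to $\|g\|_{r_1}$. Moreover,
\begin{equation}\label{Comm}
\widehat E(S_jV)-S_j\widehat E(V)\in\cO(r_0-d).
\end{equation}
Indeed, for $r\geq r_0-d$ each of the two terms obeys the required bound. For $r=0$ both are within $C2^{-j(r_0-d)}$ of $\widehat E(V)\in H^{r_0-d}$. The other values of $r$ follow by interpolation.

Now define
\begin{equation}\label{ej}
\begin{aligned}
e_j={}&\int_0^1\big(D_VE(S_jV+Z_{j,\tau})-D_VE(S_jV)\big)V_j\,d\tau\\
&+Q(S_jV)\big[\widehat E(S_jV)-S_j\widehat E(V),\,g_j\big]+R(S_jV)g_j.
\end{aligned}
\end{equation}
By Taylor's formula and \eqref{Rule}, the first term is in $\cO(2r_1-4d)$ and the second is in $\cO(r_1+r_0-3d)$. For $r\geq r_1$, \eqref{Order} bounds the $H^r$ norm of the third by $C_r(2^{j(r-1-r_1)}+2^{j(r+2d-r_0-r_1)})$. Consequently
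\begin{equation}\label{Gain}
\|e_j\|_r\leq C_r2^{j(r-r_1-1)},\qquad r\geq r_1,
\end{equation}
and $\sum e_j$ converges in $H^{r_1+1/2}$.

The first two derivatives of $V_j$ and $e_j$ in $(V,g,\fp)$ obey the same bounds. To see this, note that differentiating a tame factor replaces it by another map of loss $d$, possibly with a further argument $S_j\dot V$. Such an argument costs nothing in \eqref{Tame}, since $\|S_j\dot V\|_{r+d}\leq C_r2^{jr}\|\dot V\|_{r_0}$. The derivatives of \eqref{Comm} are expressions of the same form for the derivatives of $\widehat E$. The derivatives of $R$ were prepared in Step 1. Hence $\widetilde V$ and $\sum e_j$ are $C^1$ functions of $(V,g,\fp)$ with values in $H^{r_0}$ and $H^{r_1}$.

\emph{Step 3: The para-inverse equation.} Consider the system
\begin{equation}\label{Fixed}
V=\widetilde V,\qquad g+E(0)+\sum_{j\geq0}e_j=0.
\end{equation}
It is solved by $(V,g)=(0,0)$ whenever $E(0)=0$. At $(0,0,\fp_0)$ the derivative of $\sum e_j$ in $(V,g)$ vanishes, and so does the derivative of $\widetilde V$ in $V$. The derivative of the system is thus triangular with identities on the diagonal. The implicit function theorem in $H^{r_0}\times H^{r_1}$ gives a $C^1$ solution $(V(\fp),g(\fp))$ satisfying (i).

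The estimates of Step 2 need smallness only of the $H^d$ norms of $S_jV$ and $Z_{j,\tau}$. Hence, if $g\in H^r$ with $r\geq r_1$, they apply with $r$ in place of $r_1$. Then \eqref{Fixed} gives first $V\in H^{r-d-1}$ and next $g\in H^{r+1/2}$. By induction, $V(\fp)$ is bounded in every Sobolev space.

\emph{Step 4: Absorbing the error.} Since $V=\widetilde V$, we have $S_jV+Z_{j,\tau}=W_j+\tau V_j$. If $\fp\in\cG$, then \eqref{Approx} and \eqref{ej} give
$$
E(W_{j+1})-E(W_j)=g_j+e_j+Q(S_jV)\big[S_j\widehat E(V),g_j\big].
$$
Summing over $j$ and using \eqref{Fixed}, we find $E(V)=\sum_jQ(S_jV)[S_j\widehat E(V),g_j]$. Therefore
$$
\|E(V)\|_0\leq C\sum_j2^{j(2d-r_1)}\|g\|_{r_1}\|\widehat E(V)\|_0\leq C'\|g\|_{r_1}\big(\|E(V)\|_0+|B(V)|\big).
$$
Near $\fp_0$ we have $C'\|g\|_{r_1}<1$, which proves (ii).
\end{proof}

\section{Existence of Periodic Solutions}\label{Exist}
Fix $\kappa\in\{0,1\}$, $\gamma\in(0,1/10)$, and a base solution $(T_0,y_0,\sigma_0)$ with rotation number $\rho_0\in\cD_{2\gamma}$. If $\kappa=0$ we assume $\rho_0>0$. We write
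\begin{equation}\label{Unknown}
(T,y,\sigma,\mu)=(T_0,\ y_0+h,\ \sigma_0-ch,\ 0)+V,\qquad \fp=(\rho,\eps,h,\lambda),\qquad \fp_0=(\rho_0,0,0,0).
\end{equation}
The parameter $h$ will adjust the length of the tube. The parameter $\lambda$ does not enter $E$, and will describe the nonlinear correction of the small divisors. The map $E(V,\fp)$ of \eqref{E} is smooth tame. By \eqref{Lim},
\begin{equation}\label{Trivial}
E(0,\fp)=0\quad\text{whenever }\rho=\rho_0\text{ and }\eps=0.
\end{equation}

\subsection{Algebraic Set-up}
In this subsection $n=n(\eps y+\eps y_+)$. Put
$$
A=(A_1,A_2)=\partial_{\theta'}\bE(\theta,\theta+\rho).
$$
At the base solution,
\begin{equation}\label{A0}
A_1=\varphi'/2>0,\qquad A_2=y_+'+f'(\varphi)\varphi'/2.
\end{equation}
Hence, for $(V,\fp)$ near $(0,\fp_0)$, the formula
$$
\Gamma G=\big(G_1/A_1,\ 2\sqrt n\,\det(A,G)\big),\qquad G\in\xR^2,
$$
defines an invertible matrix function $\Gamma$. We write a variation of $(T,y)$ in the form
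\begin{equation}\label{Frame}
\dot T=T'\xi,\qquad \dot y=y'\xi+\sqrt{n(2\eps y)}\,\zeta/T'.
\end{equation}

\begin{lemma}\label{Lin}
For the variation $\dot V$ given by \eqref{Frame} and $(\dot\sigma,\dot\mu)$, we have
\begin{equation}\label{LinEq}
\Gamma\,D_VE\,\dot V=\begin{pmatrix}\Delta\xi+\cB\zeta\\ \Delta\zeta+\eps\cK\zeta\end{pmatrix}-\Gamma\begin{pmatrix}\dot\sigma\\ \dot\mu\end{pmatrix}+Q_0\big[E',(\xi,\zeta)\big].
\end{equation}
Here the linear operator $\cB$ and the bilinear map $Q_0$ are smooth tame, and
\begin{equation}\label{Kop}
\cK\zeta(\theta)=\int_\theta^{\theta+\rho}K(\theta,\tau)\zeta(\tau)\,d\tau+\int_\xT\widetilde K(\theta,\tau)\zeta(\tau)\,d\tau,
\end{equation}
with kernels $K,\widetilde K\in C^\infty(\xT^2)$ which are smooth tame in $(V,\fp)$.
\end{lemma}

\begin{proof}
Composing $(T,y)$ with a circle diffeomorphism $\psi$ changes $\bE(\theta,\theta')$ into $\bE(\psi(\theta),\psi(\theta'))$. The contribution of $\xi$ to $D_VE\,\dot V$ is therefore
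$$
\xi\,\partial_\theta\bE+\xi_+\,\partial_{\theta'}\bE=\xi E'+A\,\Delta\xi,
$$
and $\Gamma A=(1,0)$.

The function $\zeta$ changes only $y$. It acts through the endpoint values $y(\theta)$, $y(\theta')$, and through the third argument of the kernels. By \eqref{K3}, the derivatives of $X^\eps,Y^\eps,\widetilde X,\widetilde Y$ in the third argument vanish at $\eps=0$. So this last contribution is $\eps$ times an operator of the form \eqref{Kop}.

Let the subscripts $a,b$ denote partial derivatives with respect to the endpoint values. By \eqref{K1} we have $\st_a=-n\sx_a$ and $\st_b=n\sx_b$. Thus, with $f'=f'(\varphi)$,
$$
\bE_a=\big(\sx_a,\ -1-nf'\sx_a\big),\qquad \bE_b=\big(\sx_b,\ 1+nf'\sx_b\big).
$$
Write $X^-=X^\eps(y,y_+,y)$ and $X^+=X^\eps(y,y_+,y_+)$. The boundary conditions in \eqref{K1} give
$$
\partial_\theta\bE=y'\,\bE_a+T'X^-\,(-1,\ nf'),\qquad A=y_+'\,\bE_b+T_+'X^+\,(1,\ nf').
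$$
Since $A=E'-\partial_\theta\bE$, it follows that
$$
\det(A,\bE_b)=T_+'X^+,\qquad \det(A,\bE_a)=-T'X^-+\det(E',\bE_a).
$$
By \eqref{K2} and \eqref{Frame}, the endpoint contribution to the second row of \eqref{LinEq} is exactly $\zeta_+-\zeta$, up to a term bilinear in $E'$ and $\zeta$. The contribution of $\zeta$ to the first row defines $\cB$.
\end{proof}

\subsection{Approximate Right Inverse}
The operator $\cK$ has order $-1$, while the inverse of $\Delta$ loses $3/2$ derivatives. So $\eps\cK$ is not a perturbation, however small $\eps$ may be, and we must extract its leading part. Put
$$
K^+(\theta)=K(\theta,\theta+\rho),\qquad m(\theta)=K(\theta,\theta+\rho)-K(\theta,\theta).
$$
The first integral in \eqref{Kop} is an integral of multiplications composed with translations, so it has order $0$. Integrating by parts twice, we obtain for $z$ of mean zero
\begin{equation}\label{Parts}
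\cK z=m\,\partial^{-1}z+K^+\partial^{-1}\Delta z+\cK_2z,
\end{equation}
where $\cK_2$ has order $-2$. The mean of $m$ cannot be removed, and it shifts the small divisors. Accordingly we define
\begin{equation}\label{Div}
B(V,\fp)=\eps\langle m\rangle-\lambda,\qquad d_k(\rho,\lambda)=e^{ik\rho}-1+\frac\lambda{ik},
\end{equation}
and let $\cG$ be the set of parameters such that $\rho\in\cD_\gamma$ and
\begin{equation}\label{Good}
|d_k(\rho,\lambda)|\geq\gamma|k|^{-3/2}\quad\text{for all }k\neq0.
\end{equation}

\begin{lemma}\label{Inverse}
There are $\Psi,R,Q$ such that the hypotheses of Proposition \ref{IFT} hold for these $E$, $B$ and $\cG$.
\end{lemma}

\begin{proof}
Let $\chi$ be a smooth function on $\mathbb C$ with values in $[0,1]$, equal to $0$ for $|z|\leq1/2$ and to $1$ for $|z|\geq1$. Let $D_\lambda$ be the Fourier multiplier with symbol $\chi(\gamma^{-1}|k|^{3/2}|d_k|)/d_k$ for $k\neq0$, and $0$ for $k=0$. It is smooth tame and has order $3/2$ for all parameters. For $\fp\in\cG$,
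$$
(\Delta+\lambda\partial^{-1})D_\lambda z=\Delta D_0z=z-\langle z\rangle.
$$

Put $\psi=-D_0m$. Given a pair of functions $G=(G_1,G_2)$, define
\begin{equation}\label{Solve}
z=D_\lambda G_2,\qquad \zeta=z+\eps\psi\,\partial^{-1}z,\qquad \xi=D_0(G_1-\cB\zeta).
\end{equation}
Suppose $\fp\in\cG$. Then
$$
\Delta(\psi\,\partial^{-1}z)=(\langle m\rangle-m)\partial^{-1}z+\psi_+\partial^{-1}\Delta z,\qquad
\Delta z=G_2-\langle G_2\rangle-\lambda\partial^{-1}z.
$$
Together with \eqref{Parts}, this gives
\begin{equation}\label{Solved}
\begin{aligned}
\Delta\xi+\cB\zeta&=G_1-\langle G_1-\cB\zeta\rangle,\\
\Delta\zeta+\eps\cK\zeta&=G_2-\langle G_2\rangle+B\,\partial^{-1}z+\eps R_0G_2,
\end{aligned}
\end{equation}
where
$$
R_0G_2=(K^++\psi_+)\,\partial^{-1}\big(G_2-\lambda\partial^{-1}z\big)+\cK_2z+\eps\cK\big(\psi\,\partial^{-1}z\big).
$$
This formula defines $R_0$ for all parameters. It is smooth tame and has order $-1/2$.

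It remains to remove the two means. Put $\mathcal M(G)=(\langle G_1-\cB\zeta\rangle,\langle G_2\rangle)$. We claim that the linear map
\begin{equation}\label{Matrix}
\xR^2\ni(\dot\sigma,\dot\mu)\longmapsto\mathcal M\big(\Gamma(\dot\sigma,\dot\mu)\big)\in\xR^2
\end{equation}
is invertible at $(0,\fp_0)$. Let $(\dot\sigma,\dot\mu)$ be in its kernel. By \eqref{A0} we have $\langle A_1\rangle=1/2$ and $\langle A_2\rangle=0$. The second component of \eqref{Matrix} is therefore $\dot\mu$, so $\dot\mu=0$. Apply \eqref{Solve} to $G=\Gamma(\dot\sigma,0)$. By \eqref{LinEq} and \eqref{Solved}, we get a solution of the linearization of \eqref{Lim} with $\dot\rho=0$. The variation of $\bar y$ is $\langle T'\dot y-y'\dot T\rangle=\langle\zeta\rangle=0$. Lemma \ref{Twist} now gives $\dot\sigma=0$, which proves the claim.

The map \eqref{Matrix} remains invertible nearby. Given $g$, we choose $(\dot\sigma,\dot\mu)$ so that $G=\Gamma(g+(\dot\sigma,\dot\mu))$ satisfies $\mathcal M(G)=0$. We define $\Psi g=\dot V$ by \eqref{Solve} and \eqref{Frame}. Then \eqref{LinEq} and \eqref{Solved} give \eqref{Approx}, with
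$$
Rg=\eps\,\Gamma^{-1}(0,R_0G_2),\qquad Q\big[(E,B),g\big]=\Gamma^{-1}\big(Q_0[E',(\xi,\zeta)]+(0,B\,\partial^{-1}z)\big).
$$
The operator $R$ has order $-1/2$ and vanishes for $\eps=0$.
\end{proof}

\subsection{Proof of Theorems \ref{Thm1}--\ref{Thm2}}
We assume in addition that $\rho_0$ is not an isolated point of $\cD_{2\gamma}$.

\subsubsection*{Step 1: Fixing the auxiliary parameters}
Let $V(\fp)$ be given by Proposition \ref{IFT} and Lemma \ref{Inverse}. We take $r_0$ so large that $\Lambda$, $B$ and $E\in C^0(\xT)$ become $C^1$ functions of $\fp$. If $\rho=\rho_0$ and $\eps=0$, then $V(\fp)=0$ by \eqref{Trivial}. For such parameters $\widetilde Z=-q$, so
$$
B=-\lambda,\qquad \Lambda=\begin{cases}-2\pi\rho_0h&\text{if }\kappa=0,\\ -4\pi^2h&\text{if }\kappa=1.\end{cases}
$$
Hence the equations $\Lambda=B=0$ determine $C^1$ functions $h(\rho,\eps)$ and $\lambda(\rho,\eps)$ near $(\rho_0,0)$. By \eqref{Div} we have $\lambda(\rho,0)=0$.

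We obtain a $C^1$ family $(T,y,\sigma,\mu)$ depending on $(\rho,\eps)$, bounded in every Sobolev norm and equal to the base solution at $(\rho_0,0)$. It solves $E=0$ and $\Lambda=0$ whenever $\rho\in\cD_\gamma$ and \eqref{Good} holds with $\lambda=\lambda(\rho,\eps)$.

\subsubsection*{Step 2: The frequency map}
Let $s_\eps(\rho)=\sigma-c\bar y$, as in \eqref{Freq}. At $\eps=0$ we have $c\bar y=0$, because either $c=0$ or $\Lambda=-4\pi^2\bar y$. For $\rho\in\cD_{2\gamma}$ near $\rho_0$, the family at $\eps=0$ solves \eqref{Lim}. It thus has $\mu=0$ and describes a KAM circle of $\Phi_\kappa$ of height $2s_0(\rho)$. Since these $\rho$ accumulate at $\rho_0$, the $\rho$-derivative of the family at $(\rho_0,0)$ solves the linearization of \eqref{Lim} with $\dot\rho=1$ and $\dot\mu=0$. By Lemma \ref{Twist}, $s_0'(\rho_0)>0$.

Choose a small compact interval $\mathcal I$ centered at $\rho_0$. On a neighbourhood of $\mathcal I$, the maps $s_\eps$ are diffeomorphisms converging to $s_0$ in $C^1$.

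\subsubsection*{Step 3: Measure estimate}
Let $\cC=\mathcal I\cap\cD_{2\gamma}$, and let $\cC_\eps$ be the compact set of those $\rho\in\cC$ which satisfy \eqref{Good} with $\lambda=\lambda(\rho,\eps)$. For small $\eps$ we have $|\lambda|\leq C\eps$ and $|\partial_\rho\lambda|\leq1/4$ on $\mathcal I$. If the $k$-th condition fails at $\rho\in\cC$, then $|\lambda|/|k|>\gamma|k|^{-3/2}$, so that $|k|>(\gamma/C\eps)^2$. Moreover $|e^{ik\rho}-1|\leq1/4$, which confines $\rho$ to $O(|k|)$ intervals. On each of them, the function
$$
\operatorname{Im}d_k=\sin k\rho-\lambda(\rho,\eps)/k
$$
has derivative of modulus at least $|k|/2$. So the $k$-th condition removes a set of measure $O(|k|^{-3/2})$. Summing over $k$, we get $|\cC\setminus\cC_\eps|=O(\eps)$.

Since $s_\eps\to s_0$ in $C^1$, the indicator function of $s_\eps(\cC)$ converges to that of $s_0(\cC)$ in $L^1$. Consequently
\begin{equation}\label{Meas}
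\big|s_0(\cC)\setminus s_\eps(\cC_\eps)\big|\longrightarrow0\qquad(\eps\to0).
\end{equation}

\subsubsection*{Step 4: Return to the gas}
Let $\eps>0$ be small, with $\eps=1/N$ if $\kappa=1$. Let $\rho\in\cC_\eps$ and $\omega=\pi N+s_\eps(\rho)$. Define $q$ by \eqref{Sub}, and consider the map \eqref{Rep} on the strip
$$
\Sigma=\big\{(\alpha,\beta)=(T(\theta_1),T(\theta_2)):\ 0\leq\theta_2-\theta_1\leq2\pi N+\rho\big\}.
$$
We show that characteristics of the same family do not meet. Put $\vartheta=(\theta_2-\theta_1)/(2\pi N+\rho)\in[0,1]$. By \eqref{xab} and \eqref{K3},
$$
-2T'(\theta_1)\,x_\alpha=(T'+\vartheta cy')(\theta_1)+O(\eps),\qquad
2T'(\theta_2)\,x_\beta=(T'-\vartheta cy')(\theta_2)+O(\eps).
$$
By \eqref{Base}, if $\mathcal I$ and $\eps$ are small, then $-x_\alpha$ and $x_\beta$ lie between two positive constants on $\Sigma$. By \eqref{Char}, so do $t_\alpha$ and $t_\beta$, and the Jacobian $t_\alpha x_\beta-t_\beta x_\alpha$ is bounded below.

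The function $x$ equals $0$ on one side of $\Sigma$ and $\omega$ on the other. Each of its level sets is the graph of an increasing function of $\alpha$, along which $t$ increases and gains $2\pi$ per period. Hence $(t,x)$ is a smooth diffeomorphism from $\Sigma$ onto $\xR\times[0,\omega]$. By \eqref{Char}, the functions $a=q(\alpha)$ and $b=q(\beta)$ solve \eqref{Riemann}. They are smooth and $2\pi$-periodic in $t$, and
$$
u(t,0)=0,\qquad u(t,\omega)=\eps\big(f(t-\pi N)-\mu\big).
$$
Integrating $v_t=u_x$ over $[0,2\pi]\times[0,\omega]$ gives $\mu=0$. The equation $\Lambda=0$ gives the prescribed length. We have thus found a periodic solution.

Its amplitude and first derivatives are $O(\eps)$ in the present variables. After undoing the scaling by $\omega$, this gives the bounds of Theorem \ref{Thm2}. If $\kappa=0$, all derivatives of the diffeomorphism and of its inverse are bounded, which gives the bounds of Theorem \ref{Thm1}.

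\subsubsection*{Step 5: Conclusion}
An area-preserving twist map has at most one invariant circle with a given irrational rotation number \cite[Section 13.2]{KH}. So every KAM circle of $\Phi_\kappa$ with rotation number $\rho\in\cC$ has height $2s_0(\rho)$.

Let $\gamma$ run through a sequence tending to $0$. Each $\cD_{2\gamma}$ has at most countably many isolated points. Its remaining points which are rotation numbers of KAM circles, positive if $\kappa=0$, are covered by countably many of the intervals $\mathcal I$. Hence, up to a countable set, the set of the corresponding half-heights is a countable union of compact sets $s_0(\cC)$. For $\kappa=0$ this set has full measure in $(0,\infty)$. For $\kappa=1$ its intersection with $[0,\pi]$ is $\cS$.

Finitely many of the sets $s_0(\cC)$ therefore cover $(0,L]$, respectively $\cS$, up to measure $\eta/2$. We take the union of the corresponding sets $s_\eps(\cC_\eps)$ and intersect it with $[0,L]$, respectively $[0,\pi]$. By \eqref{Meas} and Step 4, it has the required properties for small $\eps$. \qed

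\subsection{Proof of Theorem \ref{Thm3}}
We keep the normalization of Section \ref{Model}, with $\kappa=1$ and $c=\pi\nu\neq0$. Let $q$ be the trace at the wall of one of the given solutions. The characteristic leaving the wall at time $\alpha$ reaches the piston at a time $t(\alpha)$ and returns at a time $\beta(\alpha)$. Both are increasing homeomorphisms commuting with translation by $2\pi$.

The characteristic coordinates map $\xR\times[0,\omega]$ onto $\{\alpha\leq\beta\leq\beta(\alpha)\}$ by a $C^1$ diffeomorphism. Its inverse solves the first two equations in \eqref{Char}, with $x=0$ and $t=\alpha$ on the diagonal. These equations can be written
$$
(t+nx)_\alpha=n_\alpha x,\qquad (t-nx)_\beta=-n_\beta x,
$$
so Gronwall's lemma in $\beta-\alpha$ gives uniqueness. Hence the formulas \eqref{Rep} hold.

We first show that $q=O(1/N)$. The function $\beta(\alpha)-\alpha$ differs from the constant $\varrho=\beta(0)$ by at most $2\pi$. Let $\overline X(a,b)$ be the mean of $X(a,b,q(\tau))$ over a period. Then \eqref{Rep} gives
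$$
\omega=\varrho\,\overline X\big(q(\alpha),q(\beta(\alpha))\big)+O(1).
$$
In particular $\varrho$ is comparable to $N$. The piston condition gives $q(\beta(\alpha))-q(\alpha)=O(1/N)$. Hence $\overline X(q(\alpha),q(\alpha))$ is constant up to $O(1/N)$. If $\eta_0$ is small, the derivative of $a\mapsto\overline X(a,a)$ is close to $-\nu/2\neq0$. So the oscillation of $q$ is $O(1/N)$. The condition on the length forces $v=1$, that is $a+b=0$, at some point. Therefore $y=Nq$ is bounded.

It follows that $\beta(\alpha)-\alpha=2\pi N+O(1)$. By \eqref{K3}, at the piston we have $\ell-x=-2\pi\langle y\rangle+O(1/N)$. The condition on the length then gives $\langle y\rangle=O(1/N)$. Put
$$
I_N=s_N+cy,\qquad \varphi=t(\alpha)-\pi N,\qquad \alpha^*=\beta(\alpha)-2\pi N.
$$
Inserting \eqref{K3} in \eqref{Rep}, as in Subsection \ref{Limit}, we obtain
\begin{equation}\label{Almost}
\varphi=\alpha+I_N(\alpha)+O(1/N)=\alpha^*-I_N(\alpha^*)+O(1/N),\qquad I_N(\alpha^*)=I_N(\alpha)-cf(\varphi).
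\end{equation}
Now $\varphi$ is increasing both as a function of $\alpha$ and as a function of $\alpha^*$. Hence
$$
|I_N(\alpha_1)-I_N(\alpha_2)|\leq|\alpha_1-\alpha_2|+O(1/N)\qquad\text{for all }\alpha_1,\alpha_2.
$$
A subsequence of $I_N$ thus converges uniformly to a periodic Lipschitz function $I$ of mean $s$. By \eqref{Almost}, the map \eqref{Map} sends the graph of $I$ into itself. A continuous injective map of a circle into itself is onto, so the graph is invariant. In the coordinates $(\varphi,J)$ it is an invariant circle of $\Phi$ of height $2s$. \qed

\end{document}
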